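\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{On finite time blowup for the Schr\"odinger--improved Boussinesq system in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the system
$$
i\partial_tu+\Delta u=nu,\qquad
\partial_t^2n-\Delta n-\Delta\partial_t^2n=\Delta\big(|u|^2+\nu|n|^{p-1}n\big)
\quad\mbox{in }\R^{1+3},
$$
where $\nu\ge0$ and $p>1$. For $\nu=0$ its finite energy solutions are known to be global in one and two space dimensions. We prove that in three dimensions finite time blowup occurs from smooth compactly supported data of every positive mass. The blowup is stable under radial perturbations, has the rate $\|\nabla u(t)\|_{L^2}\sim(T-t)^{-2}$, and concentrates almost all of the mass at one point. For $\nu>0$ we show that all regular finite energy solutions are global if and only if $p>\frac32$.
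\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{main}
\left\{\begin{array}{l}
i\partial_tu+\Delta u=nu,\\[2pt]
\partial_t^2n-\Delta n-\Delta\partial_t^2n=\Delta\big(|u|^2+\nu|n|^{p-1}n\big),\\[2pt]
(u,n,\partial_tn)|_{t=0}=(u_0,n_0,n_1),
\end{array}\right.
\end{equation}
where $x\in\R^3$, $u$ is complex valued, $n$ is real valued, $\nu\ge0$ and $p>1$.

For $\nu=0$, \eqref{main} is the Schr\"odinger--improved Boussinesq system. It comes from the Zakharov system for Langmuir waves \cite{Za} when the dispersion relation $\omega^2=|\xi|^2$ of ion sound is replaced by $\omega^2=|\xi|^2/(1+|\xi|^2)$; see \cite{Ma,OTs}. For $\nu>0$ it is also called the nonlinear Schr\"odinger--IMBq system \cite{CO}.

The mass $\|u\|_{L^2}^2$ is conserved. If $n_1\in\dot H^{-1}$, so is the energy
\begin{equation}\label{energy}
\begin{aligned}
E={}&\|\nabla u\|_{L^2}^2+\int n|u|^2\,dx+\frac12\|n\|_{L^2}^2+\frac{\nu}{p+1}\|n\|_{L^{p+1}}^{p+1}\\
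&+\frac12\|\partial_tn\|_{L^2}^2+\frac12\|\partial_tn\|_{\dot H^{-1}}^2 .
\end{aligned}
\end{equation}
Under the mass preserving dilation $(\lambda^{-3/2}u(x/\lambda),\lambda^{-2}n(x/\lambda))$, the first four terms scale like $\lambda^{-2}$, $\lambda^{-2}$, $\lambda^{-1}$ and $\lambda^{1-2p}$. Thus the energy does not prevent concentration when $\nu=0$ or $p<\frac32$, and the power $p=\frac32$ is critical.

For $\nu=0$, Ozawa and Tsutaya \cite{OTs} proved local well-posedness in $L^2$ in dimensions at most three, and global well-posedness in the energy space in dimensions one and two. See also Akahori \cite{Ak}, and Ozawa and Tomioka \cite{OTo} for planar domains. No smallness is needed in the plane, where the Zakharov system does have blowup solutions \cite{GM}. Cho and Ozawa \cite{CO} proved global existence for small data in dimensions three and four when $\nu=0$. With the power nonlinearity they obtained global existence in dimensions one and two, and a blowup criterion in dimension three. As far as we know, it has remained open whether large solutions in $\R^3$ are global.

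For the three dimensional Zakharov system, finite time blowup was recently proved by Yin \cite{Yin}, who constructed asymptotically self-similar solutions, and by Liu \cite{Liu}, who completed the virial argument of Merle \cite{Me}. The high frequency behaviour of \eqref{main} is different. There $n$ behaves like a field of uncoupled oscillators, and its momentum contains the term $\partial_tn\,\nabla n$, which the energy does not control.

Our purpose is to settle the question in $\R^3$. We prove the following.
\begin{itemize}
\item If $\nu=0$, or if $p<\frac32$, there are data in $C_c^\infty$ of any given positive mass whose solutions blow up at a finite time $T$, with
$$
\|\nabla u(t)\|_{L^2}\sim(T-t)^{-2},\qquad \|n(t)\|_{L^2}\sim(T-t)^{-1}.
$$
This behaviour holds on an open set of radial data (Theorem \ref{blow}).
\item If $\nu>0$ and $p>\frac32$, all regular finite energy solutions are global (Theorem \ref{global}).
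\item If $\nu>0$ and $p=\frac32$, they are global when the mass is at most $c\nu$, and blowup occurs at every mass larger than $C\nu$.
\end{itemize}

In Section 2 we collect linear estimates for Schr\"odinger operators with $L^2$ potentials. Section 3 contains the local theory and shows that, for $\nu=0$, no solution blows up at a slower rate than the one above. Section 4 treats global existence.

In Section 5 we study the equation
\begin{equation}\label{limit}
\partial_t^2V=Q[V]^2,
\end{equation}
where $Q[V]$ is the normalized ground state of $-\Delta-V$. It describes $V=-n$ at small scales, where $u$ moves much faster than $n$ and follows the ground state. The flow of \eqref{limit} preserves the cone of radially nonincreasing functions. We show that every solution in this cone blows up, with asymptotic bounds that do not depend on the data. This takes the place of a blowup profile and its spectral analysis.

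In Section 6 we pass from \eqref{limit} to \eqref{main} by an iteration over scales. The main point is that the distance to the cone contracts at each step. To keep $u$ near the ground state we use the integration by parts behind Kato's adiabatic theorem \cite{K1}. For the Landau--Pekar equations, nonlinear adiabatic theorems were proved in \cite{FG,LRSS}, and the persistence of the spectral gap in \cite{FRS}. Here the gap has to be kept open through infinitely many scales.

We end the introduction with notation. We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$, $\|\cdot\|=\|\cdot\|_2$ and $\langle f,g\rangle=\int f\bar g\,dx$. Radial functions are identified with functions of $r=|x|$. We put $Y=L^2\cap L^\infty$ and
$$
X=H^1\times L^2\times L^2\ \mbox{ if }\nu=0,\qquad X=H^2\times Y\times Y\ \mbox{ if }\nu>0,
$$
the last two components being real. The closed convex cone of nonnegative, radial, nonincreasing functions in $L^2$ is denoted by $\cC$. Its elements are taken right continuous in $r$, and $d(f)$ is the $L^2$ distance from $f$ to $\cC$. Finally, $A\sim B$ means $C^{-1}B\le A\le CB$.

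\section{Linear estimates}

For real $V\in L^2$ the operator $H_V=-\Delta-V$ is self-adjoint on $H^2$, with essential spectrum $[0,\infty)$. We shall often use the inequalities
\begin{equation}\label{GN}
\|f\|_4^2\le C\|f\|^{\frac12}\|\nabla f\|^{\frac32},\qquad
\|f\|_\infty^2\le C\|\nabla f\|\,\|\Delta f\|.
\end{equation}

\subsection{The propagator}
Let $V\in C^1([0,t'];L^2)$, $W=\partial_tV$ and $h>0$. Then $t\mapsto H_{V(t)}$ is $C^1$ with values in the bounded operators from $H^2$ to $L^2$. By Kato's theorem (\cite{K2}, \cite[Theorem X.70]{RS}), the equation
\begin{equation}\label{lin}
ih\,\partial_tu=H_Vu
\end{equation}
has a unitary propagator which is strongly continuous on $L^2$ and $H^2$. By interpolation it is strongly continuous on $H^1$. Any two $H^2$ solutions $u,v$ satisfy
\begin{equation}\label{pair}
\frac d{dt}\langle H_Vu,v\rangle=-\langle Wu,v\rangle ,
\end{equation}
and by density this extends to $H^1$ solutions. For an $H^2$ solution $u$, taking the supremum over $v$ with $\|v\|=1$ gives
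\begin{equation}\label{Hu}
\|H_{V(t)}u(t)\|\le\|H_{V(0)}u(0)\|+\int_0^t\|Wu\|\,ds .
\end{equation}

\begin{lemma}\label{H2}
Let $u$ be an $H^2$ solution of \eqref{lin}, and suppose that $\|u\|_{H^1}+\|V\|+\|W\|\le A$ on $[0,t']$. Then
$$
\|\Delta u(t)\|\le8\|\Delta u(0)\|+C_A(1+t)^2,
$$
where $C_A$ does not depend on $h$.
\end{lemma}

\begin{proof}
Put $z=\|H_Vu\|$. By \eqref{GN}, $\|Vu\|+\|Wu\|\le C_A\|\Delta u\|^{1/2}$. Hence $z\le2\|\Delta u\|+C_A$ and $\|\Delta u\|\le2z+C_A$. Now \eqref{Hu} gives $z(t)\le z(0)+C_A\int_0^t(1+z)^{1/2}ds$, so that $z(t)\le2z(0)+C_A(1+t)^2$.
\end{proof}

\subsection{Ground states}
Let $G(V)=-\inf\operatorname{spec}H_V$, that is,
$$
G(V)=\sup_{\|f\|=1}\int\big(V|f|^2-|\nabla f|^2\big)\,dx .
$$
The function $G$ is nondecreasing in $V$. By \eqref{GN} it is Lipschitz on bounded sets of $L^2$, and
\begin{equation}\label{Keller}
0\le G(V)\le C\|V\|^4 .
\end{equation}
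If $V$ is radial and $G(V)>0$, then $-G(V)$ is a simple eigenvalue with a positive radial eigenfunction $Q[V]\in H^2$, normalized by $\|Q[V]\|=1$. Let $S[V]$ be the operator on radial $L^2$ functions which vanishes on $Q[V]$ and inverts $H_V+G(V)$ on its orthogonal complement. For $L\ge1$ we set
$$
\cK_L=\{V\in L^2 \mbox{ real and radial}:\ \|V\|\le L,\ G(V)\ge1/L\}.
$$

\begin{lemma}\label{gs}
$(1)$ The set $\cK_L$ is weakly compact, and $V\mapsto Q[V]$ is continuous from $\cK_L$ with the weak topology to $H^1$.

$(2)$ On the radial potentials with $G>0$, the maps $V\mapsto Q[V]\in H^2$ and $V\mapsto S[V]\in\mathcal L(L^2_{rad},H^2)$ are smooth. These maps and their first two derivatives are bounded on each $\cK_L$. Moreover, $G'(V)W=\int WQ[V]^2dx$.
\end{lemma}

\begin{proof}
The embedding $H^1_{rad}\subset L^4$ is compact \cite{St}. So the products $f\bar g$, with $f,g$ in the unit ball of $H^1_{rad}$, form a precompact subset of $L^2$. If radial potentials $V_k$ converge weakly to $V$, it follows that $H_{V_k}\to H_V$ in the norm of $\mathcal L(H^1_{rad},H^{-1}_{rad})$. Hence the resolvents converge in the norm of $\mathcal L(H^{-1}_{rad},H^1_{rad})$. This gives $G(V_k)\to G(V)$ and proves (1).

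By (1) and the same convergence, the distance from $-G(V)$ to the rest of the radial spectrum is at least some $\gamma_L>0$ on $\cK_L$. On the circle $|z+G(V)|=\gamma_L/2$ the resolvent is therefore bounded from $L^2_{rad}$ to $H^2$, uniformly on $\cK_L$. The ground state projection and $S[V]$ are contour integrals over this circle. Since multiplication by $W\in L^2$ has norm at most $C\|W\|$ from $H^2$ to $L^2$, the Neumann series gives (2).
\end{proof}

\section{Existence I: local solutions}

From now on $V=-n$ and $W=\partial_tV$. With $J=(1-\Delta)^{-1}$ the system \eqref{main} reads
\begin{equation}\label{sys}
i\partial_tu=H_Vu,\qquad \partial_t^2V=(1-J)\big(|u|^2-V-\nu|V|^{p-1}V\big).
\end{equation}
The kernel $e^{-|x|}/(4\pi|x|)$ of $J$ is positive, has integral one and belongs to $L^2$. Thus $J$ is bounded from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$, and $1-J$ is bounded on $L^2$ and on $L^\infty$.

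The next proposition is a variant of the local theory in \cite{OTs,CO}. We include the proof in order to have the form that we need.

\begin{proposition}\label{local}
For data in $X$, \eqref{sys} has a unique maximal solution $(u,V,W)\in C([0,T);X)$. The mass is conserved, $V\in C^2([0,T);L^2)$, and radial symmetry is preserved. If $T<\infty$, then $\|V\|+\|W\|$ is unbounded when $\nu=0$, and the norm in $X$ is unbounded when $\nu>0$. If $\nu=0$ and the data lie in $(H^k)^3$ for an integer $k\ge1$, so does the solution on $[0,T)$.
\end{proposition}

\begin{proof}
Let $\nu=0$. By the Strichartz estimates \cite{Ca}, the solution of $i\partial_tu+\Delta u=F$ is bounded in $L^\infty_tL^2\cap L^{8/3}_tL^4$ by $C\|u(0)\|+C\|F\|_{L^{8/5}_tL^{4/3}}$. On an interval of length $\tau$,
$$
\|Vu\|_{L^{8/5}_tL^{4/3}}\le\tau^{\frac14}\|V\|_{L^\infty_tL^2}\|u\|_{L^{8/3}_tL^4},\qquad
\||u|^2\|_{L^1_tL^2}\le\tau^{\frac14}\|u\|_{L^{8/3}_tL^4}^2 .
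$$
A contraction argument gives a unique solution with $u\in C_tL^2\cap L^{8/3}_tL^4$ and $V\in C^1_tL^2$, for a time depending only on the $L^2$ norms of the data. By uniqueness for the linear equation, $u$ is given by the propagator of \eqref{lin}. Thus $u\in C_tH^1$, its mass is constant, and $V\in C_t^2L^2$. Higher regularity persists on the same interval because
\begin{gather*}
\|Vu\|_{W^{k,4/3}}\le C\big(\|V\|\|u\|_{W^{k,4}}+\|V\|_{H^k}\|u\|_4\big),\\
\||u|^2\|_{H^k}\le C\|u\|_4\|u\|_{W^{k,4}}.
\end{gather*}

Let $\nu>0$, and let $N$ bound the norm of the data in $X$. Consider the set of $V\in C^1([0,\tau];L^2)$ with the given initial values and $\|V\|_Y+\|\partial_tV\|_Y\le2N$. It is complete in the metric of $C^1_tL^2$. For such $V$ and $\tau\le1$, the solution $u[V]$ of \eqref{lin} with $h=1$ is bounded in $H^2$ by \eqref{Hu}. Duhamel's formula gives
$$
\|u[V]-u[V']\|_{L^\infty_tL^2}\le C_N\tau\|V-V'\|_{L^\infty_tL^2}.
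$$
So the right side of the second equation in \eqref{sys} is bounded in $Y$, and is Lipschitz in $V$ for the $L^\infty_tL^2$ norm. Integrating it twice defines a contraction for small $\tau=\tau(N)$. The equation then shows that $V\in C^2_tY$.
\end{proof}

Suppose that $u$ solves \eqref{lin} and that $\partial_t^2V=|u|^2+R$. By \eqref{pair},
\begin{equation}\label{calE}
\cE:=\langle H_Vu,u\rangle+\tfrac12\|W\|^2\qquad\mbox{satisfies}\qquad\frac{d\cE}{dt}=\langle W,R\rangle .
\end{equation}
This gives a lower bound for the blowup rate which needs no symmetry.

\begin{proposition}\label{lower}
Let $\nu=0$ and $T<\infty$. Then there is $c>0$ such that $\sup_{s\le t}\|n(s)\|\ge c(T-t)^{-1}$ for $t$ near $T$.
\end{proposition}

\begin{proof}
Put $y(t)=1+\sup_{s\le t}\|V(s)\|$ and $z(t)=\sup_{s\le t}\|W(s)\|$. Here $\|R\|\le Cy$. By \eqref{Keller} and \eqref{calE}, $z^2\le C+CTyz+Cy^4$, so $z\le Cy^2$. Hence $y'\le Cy^2$ almost everywhere, and $y\to\infty$ as $t\to T$ by Proposition \ref{local}. Integrating from $t$ to $T$ gives the claim.
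\end{proof}

\section{Existence II: global solutions}

\begin{theorem}\label{global}
There is an absolute constant $c_0>0$ with the following property. Let $\nu>0$, $(u_0,n_0,n_1)\in X$ and $n_1\in\dot H^{-1}$. Suppose that $p>\frac32$, or that $p=\frac32$ and $\|u_0\|^2\le c_0\nu$. Then the solution of \eqref{main} is global, and
$$
\|u(t)\|_{H^1}+\|n(t)\|+\|\partial_tn(t)\|\le C,\qquad\|u(t)\|_{H^2}\le C(1+|t|)^2.
$$
\end{theorem}

\begin{proof}
By time reversal it suffices to consider $t\ge0$. The last two terms of \eqref{energy} add up to $\frac12\|(1-J)^{-1/2}W\|^2$. Hence \eqref{pair} and \eqref{sys} show that $E$ is finite and conserved. By the H\"older and Gagliardo--Nirenberg inequalities,
$$
\Big|\int V|u|^2dx\Big|\le C\|u_0\|^{2-\frac3{p+1}}\big(\|V\|_{p+1}^{p+1}\big)^{\frac1{p+1}}\big(\|\nabla u\|^2\big)^{\frac3{2(p+1)}}.
$$
The last two exponents have sum $\frac5{2(p+1)}$, which is less than one for $p>\frac32$. For $p=\frac32$ the right side equals
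$$
C\big(\|u_0\|^2/\nu\big)^{\frac25}\big(\nu\|V\|_{5/2}^{5/2}\big)^{\frac25}\big(\|\nabla u\|^2\big)^{\frac35}.
$$
In both cases Young's inequality shows that $\|u\|_{H^1}$, $\|V\|$, $\|V\|_{p+1}$ and $\|W\|$ are bounded. Lemma \ref{H2} gives the $H^2$ estimate.

It remains to bound $V$ and $W$ in $L^\infty$. Put
$$
e=1+\frac12W^2+\frac\nu{p+1}|V|^{p+1},\qquad m(t)=\|e(t)\|_\infty^{1/2}.
$$
Then $\partial_te=Wg$, where $g=(1-J)(|u|^2-V)+\nu J(|V|^{p-1}V)$. So $|\partial_te^{1/2}|\le|g|$. We have $\|V\|_\infty\le Cm^{2/(p+1)}\le Cm$ and
$$
\|J(|V|^{p-1}V)\|_\infty\le C\|V\|_{2p}^p\le C\|V\|_{p+1}^{\frac{p+1}2}\|V\|_\infty^{\frac{p-1}2}\le Cm .
$$
Therefore $m(t)\le m(0)+C\int_0^t\big((1+s)^2+m(s)\big)ds$. Gronwall's inequality and Proposition \ref{local} finish the proof.
\end{proof}

\section{Blowup for the limit equation}

\subsection{Monotone potentials}
If $V\in\cC$ and $G(V)>0$, we define $\ell(V)>0$ by
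$$
\int_{|x|\le\ell(V)}Q[V]^2dx=\frac12 .
$$
The following facts rest on classical comparison arguments for the radial equation; see \cite{GrM} for many results of this kind.

\begin{lemma}\label{shape}
Let $V\in\cC$ with $G=G(V)>0$. Write $Q=Q[V]$, $\rho=Q^2$ and $\ell=\ell(V)$.

$(1)$ $Q'(r)<0$ for $r>0$, and $\rho$ is a convex function of $r^2$.

$(2)$ $G\ge V(r)-\pi^2r^{-2}$ for $r>0$, and $G\le V(r)+\ell^{-2}$ for $0<r\le\ell/2$.

$(3)$ $\rho(\ell/4)\ge\frac3{16\pi}\ell^{-3}$.

$(4)$ $\ell(V+U)\le\ell(V)$ for every $U\in\cC$.
\end{lemma}

\begin{proof}
(1) Put $g=V-G$. This function is nonincreasing, tends to $-G$, and satisfies $\int gQ^2dx=\|\nabla Q\|^2>0$. So there is $r_*\in(0,\infty)$ such that $g>0$ on $(0,r_*)$ and $g\le0$ on $(r_*,\infty)$. The eigenvalue equation gives
$$
A(r):=-r^2Q'(r)=\int_0^rg(s)Q(s)s^2\,ds .
$$
Thus $A$ is positive on $(0,r_*]$ and nonincreasing afterwards. If $A$ vanished at some $r>r_*$, then $Q$ would be nondecreasing from there on, which is impossible. Hence $Q'<0$.

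On $(0,r_*)$ the function $gQ$ is nonincreasing, and so is its average $3A(r)/r^3$. On $[r_*,\infty)$ the function $A(r)/r^3$ is nonincreasing because $A$ is positive and nonincreasing. So $-Q'(r)/r$ is nonincreasing on $(0,\infty)$. This means that $Q$ is convex in $r^2$. Since $Q>0$, the same holds for $\rho$.

(2) and (3). The first inequality in (2) follows by testing $H_V$ with the first Dirichlet eigenfunction of the ball of radius $r$.

Let $\psi=rQ$. Then $\psi\in H^2(0,\infty)$, $\psi(0)=0$ and $\psi''=-g\psi$. Suppose that $g(r)=-k^2$ with $k>0$. On $[r,\infty)$ we have $\psi''\ge k^2\psi$, so $e^{-ks}(\psi'(s)+k\psi(s))$ is nondecreasing there. It tends to zero, and therefore
\begin{equation}\label{decay}
-\psi'/\psi\ge k\quad\mbox{on }[r,\infty).
\end{equation}
It follows that $(-\psi'/\psi)'=(\psi'/\psi)^2+g\ge0$ almost everywhere. Thus $\psi$ is log-concave.

Put $P(r)=\int_{|x|>r}\rho\,dx$ and $w=-P'/P$. Then
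$$
\frac1{w(r)}=\int_0^\infty\frac{\psi(r+s)^2}{\psi(r)^2}\,ds ,
$$
so $w$ is nondecreasing. Since $\int_0^\ell w\,dr=\log2$, we get
$$
w(r)\le\frac{2\log2}\ell\quad\mbox{for }r\le\frac\ell2,\qquad P(\ell/4)\ge2^{-1/4}>\frac34 .
$$
If $g(r)=-k^2<0$, then \eqref{decay} gives $w(r)\ge2k$. For $r\le\ell/2$ this implies $k\le1/\ell$, which proves (2). The annulus $\ell/4<|x|<\ell$ carries mass at least $\frac14$, and $\rho$ is decreasing. This proves (3).

(4) Let $\psi_1=rQ[V+U]$. The Wronskian $\psi\psi_1'-\psi'\psi_1$ vanishes at $0$ and at $\infty$. Its derivative is $\psi\psi_1\big(G(V+U)-G-U\big)$, and the last factor is nondecreasing. Hence the Wronskian is nonpositive, and $\psi_1/\psi$ is nonincreasing. Since $\psi$ and $\psi_1$ have the same $L^2$ norm, $\int_0^r\psi_1^2\ge\int_0^r\psi^2$ for every $r$.
\end{proof}

\subsection{Universal bounds}

\begin{proposition}\label{collapse}
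There is an absolute constant $C_*\ge1$, and for each $K\ge1$ there are numbers $0<\tau_K<T_K$, with the following property. Let $V_0,W_0\in\cC$ satisfy
$$
\|V_0\|+\|W_0\|\le K,\qquad G(V_0)\ge1/K .
$$
Then the solution of \eqref{limit} with data $(V_0,W_0)$ has a maximal existence time $T\in(\tau_K,T_K]$. The functions $V$ and $W=\partial_tV$ take values in $\cC$ and are nondecreasing in $t$. Whenever $\tau=T-t\le\tau_K$,
\begin{equation}\label{univ}
\tau\|V(t)\|+\tau^2\|W(t)\|\le C_*,\qquad\tau^4G(V(t))\ge1/C_* .
\end{equation}
\end{proposition}

\begin{proof}
Write $\rho(t)=Q[V(t)]^2$. By Lemma \ref{gs}, the equation
\begin{equation}\label{duh}
V(t)=V_0+tW_0+\int_0^t(t-s)\rho(s)\,ds
\end{equation}
can be solved locally by Picard iteration. By Lemma \ref{shape}(1) the iterates stay in $\cC$. Hence $W(t)\in\cC$, and $V(t)-V(s)\in\cC$ for $s<t$. So $G(t)=G(V(t))$ and $y(t)=\|V(t)\|$ are nondecreasing, while $\ell(t)=\ell(V(t))$ is nonincreasing. In particular $G(t)\ge1/K$, and the solution continues as long as $y$ is bounded. The quantity $\frac12\|W\|^2-G$ is constant, so
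\begin{equation}\label{Wb}
y'\le\|W\|\le K+\sqrt{2G}.
\end{equation}
Below, $C$ and $c$ denote absolute constants.

\textbf{Step 1: the lifespan.} Suppose that $\ell_0/2\le\ell(t)\le\ell_0$ on an interval $[t_0,t_1]$. Put $r_1=\ell_0/8$, $r_2=\ell_0/4$ and $r_3=2\ell_0$. On this interval, Lemma \ref{shape}(3) gives $\rho(r_1)\ge\frac3{16\pi}\ell_0^{-3}$. Since $\rho$ is decreasing with integral one, $\rho(r_3)\le\frac3{32\pi}\ell_0^{-3}$. By convexity in $r^2$,
$$
\rho(r_1)-\rho(r_2)\ge\frac{r_2^2-r_1^2}{r_3^2-r_1^2}\big(\rho(r_1)-\rho(r_3)\big)\ge c\,\ell_0^{-3}.
$$
Every term in \eqref{duh} is nonincreasing in $r$. Therefore
$$
V(t_1,r_1)-V(t_1,r_2)\ge c\,(t_1-t_0)^2\ell_0^{-3}.
$$
Since $r_2\le\ell(t_1)/2$, Lemma \ref{shape}(2) bounds the left side by $\pi^2r_1^{-2}+\ell(t_1)^{-2}\le C\ell_0^{-2}$. Thus $t_1-t_0\le C\sqrt{\ell_0}$. We sum this over $\ell_0=2^{-k}\ell(t)$, $k\ge0$, and obtain
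\begin{equation}\label{life}
T-t\le C\sqrt{\ell(t)} .
\end{equation}
In particular $T<\infty$, and so $y(t)\to\infty$ as $t\to T$.

\textbf{Step 2: upper bounds.} Every $V\in\cC$ satisfies $V(r)\le Cr^{-3/2}\|V\|$. By Lemma \ref{shape}(2) with $r=\ell/2$ and by \eqref{life},
\begin{equation}\label{Gb}
G\le C\big(\tau^{-3}y+\tau^{-4}\big).
\end{equation}
At $t=0$ this gives $T\le T_K$ for some $T_K$ depending only on $K$. From \eqref{Wb} and \eqref{Gb},
$$
y'\le K+C\tau^{-\frac32}y^{\frac12}+C\tau^{-2}\le K+\frac y{2\tau}+C\tau^{-2}.
$$
Hence $(\tau^{1/2}y)'\le K\tau^{1/2}+C\tau^{-3/2}$, and integration gives $\tau y\le C+C_K\tau^{1/2}$. So there is an absolute constant $C_1$ such that $y\le C_1/\tau$ when $\tau$ is small in terms of $K$. For such $\tau$, \eqref{Gb} and \eqref{Wb} also give $\|W\|\le C\tau^{-2}$.

\textbf{Step 3: lower bounds.} By \eqref{Keller} and \eqref{Wb}, $y'\le C(y+\sqrt K)^2$. Since $y\to\infty$, we get $y+\sqrt K\ge c/\tau$ on $[0,T)$. Thus $T\ge c/K$, and there is an absolute constant $c_1>0$ such that $y\ge c_1/\tau$ when $\tau$ is small in terms of $K$. Let $\Lambda=\max(2,2C_1/c_1)$. For such $\tau$, \eqref{Wb} and the monotonicity of $G$ give
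$$
\frac{c_1}{2\tau}\le y(t)-y(T-\Lambda\tau)\le\Lambda\tau\big(K+\sqrt{2G(t)}\big).
$$
Hence $G(t)\ge c\tau^{-4}$ for $\tau\le\tau_K$, provided $\tau_K$ is small enough.
\end{proof}

\section{Finite time blowup}

Fix $\Phi_0,\Phi_1\in\cC\cap L^\infty$ such that $-\Delta-\Phi_0$ has a negative eigenvalue. For $M,\mu>0$ and $(\phi,\Psi_0,\Psi_1)\in X$ we consider the data
\begin{equation}\label{data}
u_0=\frac{\sqrt M}{\mu^3}\,\phi\Big(\frac x{\mu^2}\Big),\quad
n_0=-\frac1{\mu^4}\Psi_0\Big(\frac x{\mu^2}\Big),\quad
n_1=-\frac{\sqrt M}{\mu^5}\Psi_1\Big(\frac x{\mu^2}\Big),
\end{equation}
and we put
$$
\sigma=(1+\sqrt M)\mu^3+M^{-1}\big(\mu^2+\nu\mu^{6-4p}\big).
$$

\begin{theorem}\label{blow}
Suppose that $\nu=0$, or that $\nu>0$ and $1<p\le\frac32$. Let $0<\varepsilon<\frac12$. There are $\eta,\sigma_0>0$, depending only on $\Phi_0,\Phi_1,p,\varepsilon$, such that the following holds. Let $\sigma\le\sigma_0$, and let $(\phi,\Psi_0,\Psi_1)$ be radial with
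$$
\big\|(\phi,\Psi_0,\Psi_1)-(Q[\Phi_0],\Phi_0,\Phi_1)\big\|_X<\eta .
$$
Then the solution of \eqref{main} with data \eqref{data} has a finite maximal existence time $T$. For $0\le t<T$ it satisfies
\begin{gather}
\|\nabla u(t)\|\sim(T-t)^{-2},\quad\|n(t)\|\sim(T-t)^{-1},\quad\|\partial_tn(t)\|\le C(T-t)^{-2},\label{rates}\\
\int_{|x|\le C(T-t)^2}|u(t,x)|^2dx\ge(1-\varepsilon)M .\label{conc}
\end{gather}
The constants here depend only on $\Phi_0,\Phi_1,p,\varepsilon$ and $M$.
\end{theorem}

\begin{remark}
If $\nu=0$ or $p<\frac32$, the condition $\sigma\le\sigma_0$ holds for every $M>0$ and all small $\mu$. If $p=\frac32$, it holds for small $\mu$ as soon as $M>\nu/\sigma_0$. We may take $\Psi_0=\Phi_0$, $\Psi_1=\Phi_1$ and $\phi$ in $C_c^\infty$, with $\|\phi\|=1$. The data are then smooth and compactly supported, with mass $M$ and finite energy. Together with Theorem \ref{global}, this gives the three statements of the introduction.
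\end{remark}

\begin{remark}
Let $\nu=0$. The solutions with data in $C_c^\infty$ are smooth on $[0,T)$ by Proposition \ref{local}, and the rate of $\|n\|$ is the slowest possible by Proposition \ref{lower}. For these data,
$$
E=M\mu^{-4}\big(\langle H_{\Phi_0}\phi,\phi\rangle+\tfrac12\|\Phi_1\|^2\big)+O(\mu^{-2}),
$$
so blowup occurs with energies of both signs. We make no claim about nonradial perturbations, or about convergence to a single profile.
\end{remark}

\begin{remark}
The proof is unchanged if $J$ is replaced by $0$. Hence Theorem \ref{blow} also holds for the system $i\partial_tu+\Delta u=nu$, $\partial_t^2n+n=-|u|^2$, the classical dynamics of the continuum polaron of Emin and Holstein \cite{EH}.
\end{remark}

\subsection{Proof of Theorem \ref{blow}}

For a solution of \eqref{main}, a time $t_0$ and a scale $\mu$, the functions
\begin{equation}\label{resc}
M^{-\frac12}\mu^3u\big(t_0+M^{-\frac12}\mu t,\mu^2x\big),\qquad
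-\mu^4n\big(t_0+M^{-\frac12}\mu t,\mu^2x\big)
\end{equation}
will again be called $u$ and $V$. They solve
\begin{equation}\label{fast}
ih\,\partial_tu=H_Vu,\qquad\partial_t^2V=|u|^2+R,
\end{equation}
where $h=\sqrt M\mu^3$ and
\begin{equation}\label{R}
R=-J_\mu|u|^2-M^{-1}(1-J_\mu)\big(\mu^2V+\nu\mu^{6-4p}|V|^{p-1}V\big).
\end{equation}
Here $J_\mu=(1-\mu^{-4}\Delta)^{-1}$. Its kernel has $L^1$ norm $1$ and $L^2$ norm $C\mu^3$. So, if $\|u\|^2\le2$,
\begin{equation}\label{Rb}
\|R\|\le C\sigma(1+\|V\|)\big(1+\|V\|_\infty^{p-1}\big),
\end{equation}
and the last factor is absent when $\nu=0$. Replacing $\mu$ by $\theta\mu$, with $0<\theta<1$, multiplies $h$ by $\theta^3$ and does not increase $\sigma$. It replaces the state $(u,V,W)$ by
$$
D_\theta(u,V,W)=\big(\theta^3u(\theta^2x),\ \theta^4V(\theta^2x),\ \theta^5W(\theta^2x)\big).
$$
The map $D_\theta$ preserves $\|u\|$ and $\langle u,Q[V]\rangle$. It multiplies $\|V\|$ and $d(V)$ by $\theta$, $\|W\|$ and $d(W)$ by $\theta^2$, and $G(V)$ and $\cE$ by $\theta^4$.

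We call a radial state $(u,V,W)\in H^1\times L^2\times L^2$ \emph{$(K,\delta,\beta)$-good} if
\begin{gather}
\|V\|+\|W\|\le K,\qquad G(V)\ge1/K,\qquad\cE\le K,\label{g1}\\
d(V)+d(W)\le\delta,\label{g2}\\
\|u\|^2\le1+\beta,\qquad|\langle u,Q[V]\rangle|^2\ge1-\beta .\label{g3}
\end{gather}
For $K\ge2C_*$ we fix, with the notation of Proposition \ref{collapse},
\begin{equation}\label{theta}
\theta=\min\Big(\frac{\tau_{2K}}2,\ \frac1{4(1+T_{2K})}\Big).
\end{equation}
The following proposition carries a good state from one scale to the next. Its proof is given in the next subsection.

\begin{proposition}\label{step}
Let $K\ge2C_*$. There are positive constants $L,A,\delta$ and $\beta_*<1$, depending only on $K$, with the following property. For each $(K,\delta,\beta)$-good state with $\beta\le\beta_*$ there is a time $t_*\in[\theta,T_{2K}]$ as follows. Let $u\in C_tH^1$ and $V\in C_t^2L^2$ be a radial solution of \eqref{fast} on $[0,t']\subset[0,t_*]$ which starts from this state. Suppose that
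$$
0<h\le\beta_*,\qquad\|R(t)\|\le\beta_*(1+\|V(t)\|).
$$
Then on $[0,t']$,
\begin{equation}\label{along}
V\in\cK_L,\quad\|u\|_{H^1}+\|V\|+\|W\|\le A,\quad|\langle u,Q[V]\rangle|^2\ge1-\beta-Ah .
\end{equation}
If $t'=t_*$, then $D_\theta(u,V,W)(t_*)$ is $(K,\delta,\beta+Ah)$-good.
\end{proposition}

Choose $K\ge2C_*$ so that $(Q[\Phi_0],\Phi_0,\Phi_1)$ satisfies \eqref{g1} with strict inequalities. Let $0<\beta_0\le\beta_*/2$ be small in terms of $\varepsilon$. For small $\eta\le1$, the state $(\phi,\Psi_0,\Psi_1)$ is $(K,\delta,\beta_0)$-good. It is the initial state of \eqref{resc} for $t_0=0$. Put
$$
\mu_j=\theta^j\mu,\qquad h_j=\sqrt M\mu_j^3,\qquad\beta_j=\beta_0+A(h_0+\dots+h_{j-1}).
$$
Since $h_0\le\sigma$, for small $\sigma_0$ we have $h_j\le\beta_*$ and $\beta_j\le2\beta_0$ for all $j$.

We shall construct times $0=t_0<t_1<\cdots$ in the interval of existence such that the state at time $t_j$, rescaled with $\mu_j$, is $(K,\delta,\beta_j)$-good.

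\textbf{Case $\nu=0$.} Suppose that $t_j$ has been constructed. By \eqref{Rb}, Proposition \ref{step} applies for small $\sigma_0$ to the solution rescaled with $(t_j,\mu_j)$. By \eqref{along} and Proposition \ref{local}, the rescaled solution exists on $[0,t_*]$. We set
\begin{equation}\label{tj}
t_{j+1}=t_j+M^{-\frac12}\mu_jt_* ,
\end{equation}
and the last assertion of Proposition \ref{step} closes the induction.

\textbf{Case $\nu>0$.} We add to the induction hypothesis that the rescaled state at $t_j$ satisfies
\begin{equation}\label{g4}
\|\Delta u\|\le N_1,\qquad\|V\|_\infty+\|W\|_\infty\le N_2 .
\end{equation}
The constants $N_1$, and then $N_2$, are chosen large in terms of $K,\Phi_0,\Phi_1$. In particular \eqref{g4} holds for $j=0$. After that we choose $\sigma_0$ small.

Let $[0,t']\subset[0,t_*]$ be an interval on which the rescaled solution exists and $\|V\|_\infty\le(3+T_{2K})N_2$. By \eqref{Rb}, Proposition \ref{step} applies on it. By \eqref{along} and Lemma \ref{H2}, $\|\Delta u\|\le8N_1+C_A(1+T_{2K})^2\le9N_1$. Then \eqref{GN} and \eqref{R} give
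$$
\|\partial_t^2V\|_\infty\le2\|u\|_\infty^2+2\sigma\big(\|V\|_\infty+\|V\|_\infty^p\big)\le CAN_1+1 .
$$
For large $N_2$ it follows that
$$
\|V\|_\infty+\|W\|_\infty\le(2+T_{2K})N_2\quad\mbox{on }[0,t'].
$$
By continuity and Proposition \ref{local}, the solution exists and satisfies these bounds on all of $[0,t_*]$. The map $D_\theta$ multiplies each norm in \eqref{g4} by at most $\theta^4$. By \eqref{theta}, it therefore restores \eqref{g4}. We again define $t_{j+1}$ by \eqref{tj}.

\textbf{Conclusion.} In both cases $t_j$ increases to a finite limit $T$, and $T-t\sim\mu_j$ for $t\in[t_j,t_{j+1}]$. On this interval the rescaled solution satisfies \eqref{along}. Hence $\|V\|\sim1$ by \eqref{Keller}.

By Lemma \ref{gs} the set $\{Q[V]:V\in\cK_L\}$ is compact in $L^2$. So there is $\Lambda$ such that $\|Q[V]\|_{L^2(|x|>\Lambda)}\le\beta_0$ on $\cK_L$. For small $\beta_0$ we obtain
$$
\|u\|_{L^2(|x|\le\Lambda)}\ge|\langle u,Q[V]\rangle|-\beta_0\|u\|\ge\sqrt{1-2\beta_0}-2\beta_0\ge\sqrt{1-\varepsilon}.
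$$
Hardy's inequality then gives $\|\nabla u\|\ge c/\Lambda$. Undoing the scaling \eqref{resc}, we get \eqref{rates} and \eqref{conc}. In particular $T$ is the maximal existence time.\qed

\subsection{Proof of Proposition \ref{step}}

We need the fact that a small failure of monotonicity in $V$ causes a much smaller one in $Q[V]^2$. Its proof is postponed to the last subsection.

\begin{lemma}\label{cone}
Fix $L\ge1$. As $s\to0$, we have $d(Q[V]^2)=o(s)$, uniformly over all radial $V$ within $L^2$ distance $s$ of $\cC\cap\cK_L$.
\end{lemma}

In this subsection $C$ depends only on $K$. We take $\delta$ small in terms of $K$, and $\beta_*=\delta^{16}$.

\textbf{Step 1: the reference solution.} By \eqref{g2} there are $\widetilde V_0,\widetilde W_0\in\cC$ with
$$
\|V(0)-\widetilde V_0\|+\|W(0)-\widetilde W_0\|\le\delta .
$$
For small $\delta$ they satisfy the hypotheses of Proposition \ref{collapse} with $2K$ in place of $K$. Let $(\widetilde V,\widetilde W)$ be the corresponding solution of \eqref{limit}, let $\widetilde T$ be its blowup time, and put $t_*=\widetilde T-\theta$. Then $t_*\in[\theta,T_{2K}]$.

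By \eqref{univ} and monotonicity in $t$, there is $L=L(K)$ such that $\widetilde V\in\cK_{L/2}$ and $\|\widetilde W\|\le L$ on $[0,t_*]$. Choose $\delta_0=\delta_0(K)\le1$ so that every radial potential within distance $\delta_0$ of $\cK_{L/2}$ lies in $\cK_L$. We may assume $\delta<\delta_0$. Put
$$
\Gamma(t)=\|V(t)-\widetilde V(t)\|+\|W(t)-\widetilde W(t)\|,
$$
and work on the largest interval $[0,t'']\subset[0,t']$ on which $\Gamma\le\delta_0$.

On this interval $\|R\|\le C\beta_*$. So \eqref{calE} gives $\cE\le K+1$. By \eqref{GN},
$$
\|\nabla u\|^2\le\cE+\|V\|\|u\|_4^2\le K+1+C\|\nabla u\|^{\frac32}.
$$
Therefore
\begin{equation}\label{apriori}
\|u\|_{H^1}+\|V\|+\|W\|+\|\partial_t^2V\|\le C .
\end{equation}

\textbf{Step 2: the adiabatic estimate.} Write $Q=Q[V(t)]$ and $G=G(V(t))$, and denote time derivatives by dots. Since $\dot Q\perp Q$, the real function $Z=S[V]\dot Q$ satisfies $(H_V+G)Z=\dot Q$. By Lemma \ref{gs} and \eqref{apriori}, the functions $\dot Q$, $Z$ and $\dot Z$ are bounded in $H^2$. Put
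$$
a=\langle u,Q\rangle,\qquad b=\langle u,Z\rangle,\qquad q=\langle u,\dot Q\rangle .
$$
The first equation of \eqref{fast} gives
$$
\dot a=\frac ihGa+q,\qquad\dot b=\frac ih(Gb-q)+\langle u,\dot Z\rangle .
$$
Hence
$$
\bar aq=ih\Big(\frac d{dt}(\bar ab)-\bar qb-\bar a\langle u,\dot Z\rangle\Big).
$$
Since $\frac d{dt}|a|^2=2\operatorname{Re}(\bar aq)$, integration in time yields
\begin{equation}\label{adia}
|a(t)|^2\ge|a(0)|^2-Ch\ge1-\beta-Ch .
\end{equation}
Thus $\big||a|^2-1\big|\le C\beta_*$, and $\|u-aQ\|^2=\|u\|^2-|a|^2\le C\beta_*$. By \eqref{GN} and \eqref{apriori}, $\|u-aQ\|_4\le C\beta_*^{1/8}=C\delta^2$. It follows that $\||u|^2-Q^2\|\le C\delta^2$, and so
\begin{equation}\label{pert}
\partial_t^2V=Q[V]^2+F,\qquad\|F\|\le C\delta^2 .
\end{equation}

\textbf{Step 3: comparison.} The segment from $\widetilde V(t)$ to $V(t)$ lies in $\cK_L$. So Lemma \ref{gs} gives $\|Q[V]^2-Q[\widetilde V]^2\|\le C\Gamma$. By \eqref{pert} and Gronwall's inequality,
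\begin{equation}\label{close}
\Gamma(t)\le C\delta .
\end{equation}
For small $\delta$ the right side is less than $\delta_0$. Hence $t''=t'$, and \eqref{along} follows from \eqref{apriori} and \eqref{adia}.

\textbf{Step 4: the new state.} Suppose that $t'=t_*$. By \eqref{univ} and \eqref{close}, for small $\delta$ we have at time $t_*$
$$
\theta\|V\|+\theta^2\|W\|\le C_*+C\delta\le K,\qquad\theta^4G(V)\ge\frac1{C_*}-C\delta\ge\frac1K .
$$
Also $\theta^4\cE\le\theta^4(K+1)\le K$. So the new state satisfies \eqref{g1}. Conservation of mass and \eqref{adia} give \eqref{g3} with $\beta+Ah$ in place of $\beta$.

It remains to check \eqref{g2}. Since $\cC$ is a convex cone, $d$ is subadditive and positively homogeneous. By \eqref{close} and Lemma \ref{cone}, $d(Q[V(t)]^2)=o(\delta)$ uniformly on $[0,t_*]$. We integrate \eqref{pert} once and twice, and obtain
$$
d(V(t_*))+d(W(t_*))\le(1+T_{2K})\delta+o(\delta),
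$$
where the error term depends only on $K$ and $\delta$. The map $D_\theta$ multiplies the left side by at most $\theta$. By \eqref{theta} the result is at most $\frac14\delta+o(\delta)$, which is less than $\delta$ for small $\delta$.\qed

\subsection{Proof of Lemma \ref{cone}}

Let $\widetilde V\in\cC\cap\cK_L$ and $\|V-\widetilde V\|\le s$. Write $Q=Q[V]$, $\widetilde Q=Q[\widetilde V]$ and $\rho=Q^2$. For small $s$ the segment from $\widetilde V$ to $V$ lies in $\cK_{2L}$. Hence
\begin{equation}\label{lip}
\|Q-\widetilde Q\|_{H^2}\le Cs,
\end{equation}
where $C$ depends only on $L$.

Fix $0<r_1<r_2$. The set $\cC\cap\cK_L$ is weakly compact. By Lemma \ref{gs}, the map $\widetilde V\mapsto\widetilde Q$ is continuous from this set to $H^1$ and is bounded in $H^2$. It is therefore continuous into $C^1([r_1,r_2])$. By Lemma \ref{shape}(1), $\widetilde Q'\le-c<0$ on $[r_1,r_2]$, with $c$ depending only on $L,r_1,r_2$. By \eqref{lip}, $Q'<0$ on $[r_1,r_2]$ once $s$ is small in terms of $L,r_1,r_2$. Since $\widetilde Q'<0$ everywhere, the positive part of $\rho'$ satisfies
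$$
(\rho')_+\le2Q\,|Q'-\widetilde Q'|\,\mathbf 1_{r\notin[r_1,r_2]} .
$$
Define
$$
\rho^\sharp(r)=\rho(r)+\int_r^\infty(\rho')_+\,dr'=\int_r^\infty(-\rho')_+\,dr' .
$$
This function is nonnegative and nonincreasing. For radial $f$ vanishing at infinity, Hardy's inequality states that $\|f\|\le\frac23\|rf'\|$. Applying it to $\rho^\sharp-\rho$, we see that $\rho^\sharp\in\cC$ and
$$
d(\rho)\le\|\rho^\sharp-\rho\|\le\tfrac23\|r(\rho')_+\|\le Cs\sup_{r\notin[r_1,r_2]}rQ(r).
$$
For $r\le r_1$ we have $rQ\le Cr_1$, because $Q$ is bounded in $H^2$. For $r\ge r_2$,
$$
r^2Q(r)^2\le2\int_r^\infty Q|Q'|\,(r')^2dr'\le C\|Q\|_{L^2(|x|>r_2)}.
$$
By Lemma \ref{gs}(1), the right side tends to zero as $r_2\to\infty$, uniformly on $\cK_{2L}$. So the supremum can be made arbitrarily small by the choice of $r_1$ and $r_2$. This proves the lemma, and with it Theorem \ref{blow}.\qed

\end{document}
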